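\documentclass[letterpaper]{article}
\usepackage[left=3cm,right=3cm,top=3.5cm]{geometry}
\usepackage{indentfirst,amsmath,amsthm,amssymb,enumitem}

\def\Gm{\mathbb{G}_m}
\def\Fq{\mathbb{F}_q}
\def\bbA{\mathbb{A}}
\def\bbC{\mathbb{C}}
\def\bbD{\mathbb{D}}
\def\bbL{\mathbb{L}}
\def\bbP{\mathbb{P}}
\def\bbZ{\mathbb{Z}}
\def\Gl{G^\vee}
\def\gl{\mathfrak{g}^\vee}
\def\calF{\mathcal{F}}
\def\calG{\mathcal{G}}
\def\calH{\mathcal{H}}
\def\calO{\mathcal{O}}
\def\calP{\mathcal{P}}
\def\calS{\mathcal{S}}
\def\calU{\mathcal{U}}
\def\sA{\mathsf{A}}
\def\sP{\mathsf{P}}
\def\sT{\mathsf{T}}
\def\SO{\mathrm{SO}}
\def\GL{\mathrm{GL}}
\def\PGL{\mathrm{PGL}}
\def\PGSp{\mathrm{PGSp}}
\def\Gr{\mathrm{Gr}}
\def\Bun{\mathrm{Bun}}
\def\LS{\mathrm{LS}}
\def\Sht{\mathrm{Sht}}
\def\Hk{\mathrm{Hk}}
\def\Fr{\mathrm{Fr}}
\def\CT{\mathrm{CT}}
\def\Cl{\mathrm{Cl}}
\def\Ad{\mathrm{ad}}
\def\std{\mathrm{std}}
\def\pt{\mathrm{pt}}
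\def\QCoh{\mathrm{QCoh}}
\def\IndCoh{\mathrm{IndCoh}}
\def\Nilp{\mathrm{Nilp}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}

\newtheorem{defn}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem*{remark}{Remark}

\begin{document}
\title{Strongly Tempered Periods and Relative Langlands Duality\\ over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
A strongly tempered period is expected to be a square root of a central $L$-value. We prove this, with the exact constant and by one argument for all the reductive pairs considered, for everywhere unramified cusp forms over function fields of large characteristic. The parameter is assumed geometrically irreducible and liftable to the simply connected cover. The formula is the Frobenius trace of a geometric statement: the period of a Hecke eigensheaf is a spinor module. We deduce a Gross--Zagier formula for all even derivatives, in particular for $\SO_n\times\SO_{n+1}$ and $\PGSp_6\times\PGSp_4$.
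\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Strongly tempered periods}
Let $C$ be a smooth projective geometrically connected curve of genus $g\ge2$ over $\Fq$. An everywhere unramified cusp form on a split semisimple group $G$ is a finitely supported function on $\Bun_G(\Fq)$. Its period along a subgroup $H$, and the Petersson pairing, are
\begin{equation*}
P_H(f)=\sum_{y\in\Bun_H(\Fq)}\frac{f(y)}{|\Aut y|},\qquad
\langle f,f'\rangle=\sum_{y\in\Bun_G(\Fq)}\frac{f(y)f'(y)}{|\Aut y|}.
\end{equation*}
Ichino and Ikeda \cite{II10} conjectured that for $\SO_n\subset\SO_n\times\SO_{n+1}$ the square of the period is a central $L$-value. Sakellaridis and Venkatesh \cite{SV17} extended the conjecture to spherical varieties, and Wan and Zhang \cite{WZ21} made it explicit for further pairs.

Let $H\subset G$ be split connected groups over $\mathbb Q$, with $H$ reductive and $G$ semisimple. For a cocharacter $\lambda$ of a maximal torus $T_H\subset H$, put
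\begin{equation*}
\|\lambda\|=\dim\Gr_G^\lambda-2\dim\Gr_H^\lambda=\sum_{\alpha\in\Phi_G^+}|\alpha(\lambda)|-2\sum_{\beta\in\Phi_H^+}|\beta(\lambda)|.
\end{equation*}
\begin{defn}\label{st}
The pair $(G,H)$ is strongly tempered if the following conditions hold.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item $H$ has a free open orbit on $G/B$. For every simple root $\alpha$, the generic stabilizer of $H$ on $G/P_\alpha$ is $\Gm$, where $P_\alpha\supset B$ is the minimal parabolic.
\item $\|\lambda\|>0$ for $\lambda\ne0$.
\item Every $\nu$ with $\|\nu\|=1$ is minuscule for $G$.
\end{enumerate}
We then set $V=\bigoplus V_\nu$. The sum is over the $W_H$-orbits of cocharacters with $\|\nu\|=1$, and $V_\nu$ is the irreducible representation of $\Gl$ with extremal weight $\nu$.
\end{defn}
Condition (a) is the meaning of the term in \cite{BZSV}, and condition (b) is its meaning in \cite{SV17}. Examples are given in Section \ref{examples}.

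A parameter is a Weil $\Gl$-local system $\sigma$ on $C$. We call it \emph{irreducible} if its geometric monodromy lies in no proper parabolic. We call it \emph{liftable} if its geometric monodromy representation lifts to the simply connected cover of $\Gl$; this is no condition when $G$ is adjoint. Let $S_\sigma\subset\Gl$ be the centralizer of $\sigma$, and let $d_G=(g-1)\dim G$.

\begin{thm}\label{main}
Let $(G,H)$ be strongly tempered. There is a constant $p_0$, depending only on $(G,H)$, such that the following holds if $\operatorname{char}\Fq>p_0$. Let $\sigma$ be irreducible and liftable, and let $f,f^\vee$ be non-zero everywhere unramified forms whose parameters are $\sigma$ and its contragredient $\sigma^\vee$. Then
\begin{equation*}
\frac{P_H(f)P_H(f^\vee)}{\langle f,f^\vee\rangle}=\frac{q^{d_H-d_G}}{|S_\sigma|}\cdot\frac{L(\frac12,\sigma,V)}{L(1,\sigma,\Ad)}.
\end{equation*}
Moreover, $P_H(f)\ne0$ if and only if $L(\frac12,\sigma,V)\ne0$.
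\end{thm}
Ramified forms, non-liftable parameters and periods involving a Whittaker character are not treated here, and $p_0$ is not made explicit.

\subsection{Relative Langlands duality}
In the duality of \cite{BZSV}, the space $T^*(G/H)$ corresponds to the symplectic representation $V$. For Gross--Prasad pairs the local statement is proved in \cite{BFGT,BFT}. Fu \cite{Fu26} studies the opposite direction, where $V$ is on the automorphic side and is quantized by the Weil representation. Globally, $V$ is quantized on the spectral side, and the Weil representation is replaced by a spinor module.

Let $\pi\colon\Bun_H\to\Bun_G$ be the natural map, and let $\calP=\pi_!\Lambda$ be the period sheaf. Let $\calF_\sigma$ be the Hecke eigensheaf with eigenvalue $\sigma$. The space $M=H^1(C,V_\sigma)(\frac12)$ has a non-degenerate symmetric form.

\begin{thm}\label{spinor}
Let $(G,H)$ be strongly tempered. Work with D-modules over $\bbC$, or with $\ell$-adic sheaves over $\overline{\mathbb F}_p$ for $p>p_0$. Let $\sigma$ be irreducible and liftable, with $\calF_\sigma\neq0$. Then $\Hom(\calP,\calF_\sigma)$ is concentrated in one degree and is the irreducible module over the Clifford algebra $\Cl(M)$.
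\end{thm}

This is predicted in \cite{BZSV}. Liu and Wang \cite{LW25} constructed the Clifford action and treated the Rankin--Selberg case; see also \cite{Liu26}. Chen and Wang \cite{CW26} recently treated the orthogonal Gross--Prasad period over $\bbC$, using the Atiyah class and the eigensheaves attached to opers. They point to the function field formula and its higher derivative version as expected consequences.

Our proof also uses the Atiyah class, but it is uniform in $(G,H)$ and finds the rank at an Eisenstein point. To pass to finite fields we show that cuspidal sheaves do not see the boundary of $\Bun_H$. For the diagonal $G\subset G\times G$, results of this kind are in \cite{Ga17,GR25}.

\subsection{Connection with shtukas}
Suppose that $V=V_\nu$ is irreducible, and let $r\ge0$ be even. Let $\Sht_G$ and $\Sht_H$ be the stacks of iterated shtukas with $r$ legs of type $\nu$. They are smooth, and $\|\nu\|=1$ says that $\dim\Sht_G=2\dim\Sht_H$. The map $\Sht_H\to\Sht_G$ is proper \cite{Yun22}, so it defines a linear form $Z$ on the middle cohomology of $\Sht_G$ with compact supports.

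In Section \ref{shtukas} we recall the subspace $\mathbb H_\sigma$ of this cohomology attached to $\sigma$. Let $Z_\sigma$ be the restriction of $Z$ to it. Put $\mathcal L(s)=q^{(g-1)(s-\frac12)\dim V}L(s,\sigma,V)$.

\begin{thm}\label{GZ}
Keep the assumptions of Theorem \ref{main}, with $V$ irreducible. The cup product pairs $\mathbb H_\sigma$ and $\mathbb H_{\sigma^\vee}$ perfectly, and for the dual pairing
\begin{equation*}
Z_\sigma\cdot Z_{\sigma^\vee}=\frac{q^{d_H-d_G}}{|S_\sigma|\,(\log q)^r}\cdot\frac{\mathcal L^{(r)}(\frac12)}{L(1,\sigma,\Ad)}.
\end{equation*}
\end{thm}
For $\SO_n\times\SO_{n+1}$ this is an arithmetic Gan--Gross--Prasad formula for all even derivatives. The model is the theorem of Yun and Zhang \cite{YZ17} for $\PGL_2$. The Rankin--Selberg case and the diagonal cycle are treated in \cite{LW25,Wa25,Wa26}, and our deduction of Theorem \ref{GZ} from Theorem \ref{spinor} follows their strategy.

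\section{Definition of the periods}
\subsection{Notations}
The coefficient field $\Lambda$ is $\bbC$ or $\overline{\mathbb Q}_\ell$. Cohomology is geometric, and $\Hom$ and $\End$ of sheaves are derived. We write $\bbD$ for Verdier duality, $\Delta$ for diagonal maps, and $\str$ for the alternating trace. The Frobenius acts on $\Lambda(-\frac12)$ by $-\sqrt q$, so that the geometric Satake equivalence matches the classical one.

Let $\calS_W$ be the Satake sheaf of a representation $W$, and $T_W$ the Hecke functor. An eigensheaf satisfies $T_W\calF=\calF\boxtimes W_\sigma$. Its period is $\Pi(\calF)=\Hom(\calP,\calF)$. For constructible $\calF$, this is dual to $R\Gamma_c(\Bun_H,\pi^*\bbD\calF)$.

We write $\LS$ for the stack of $\Gl$-local systems, and identify $\gl$ with its dual by the Killing form.

\subsection{Eigensheaves}
We use the following results. In positive characteristic they hold for $p$ large in terms of $G$.
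\begin{enumerate}[label=(L\arabic*),itemsep=1pt]
\item Over $\bbC$ there is a Hecke equivariant equivalence $\bbL$ from D-modules on $\Bun_G$ to $\IndCoh_\Nilp(\LS)$ \cite{GLC}. It takes the vacuum Poincar\'e sheaf to a shift of $\calO$. Its projection to $\QCoh(\LS)$ is right t-exact up to a shift \cite[I, \S2]{GLC}. Up to translations and shifts, it takes the constant term $\CT_*$ to $\mathsf q_*\mathsf p^!$, where $\mathsf p\colon\LS_{P^\vee}\to\LS$ and $\mathsf q\colon\LS_{P^\vee}\to\LS_{L^\vee}$ \cite[III]{GLC}. The functor $\CT_*$ equals $\CT_!$ for the opposite parabolic, and all cuspidal objects vanish outside a fixed quasi-compact open substack \cite{DG16}.

\item For $\ell$-adic sheaves with nilpotent singular support, there is such an equivalence with a union of components of the restricted stack of local systems. In characteristic zero all components occur. Compact objects remain compact among all sheaves \cite{GR25}.

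\item Every eigensheaf has nilpotent singular support. The forgetful functor from $\sigma$-eigensheaves has a left adjoint $\sP_\sigma$. It is a colimit of shifted functors $Q\mapsto R\Gamma(C^I,T_WQ\otimes W'_\sigma)$, over a diagram depending only on $\Gl$ \cite[\S\S11--14]{AGKRRV1}.

\item For a lift of $C$ to the Witt vectors, the nearby cycles functor $\Psi$ on $\Bun_G$ commutes with Hecke functors and preserves the vacuum Poincar\'e sheaf \cite{GR25}.

\item For an irreducible parameter $\sigma$, the unramified forms with parameter $\sigma$ are the multiples of the trace function of $\calF_\sigma$ \cite{AGKRRV3,GR25}.
\end{enumerate}
Here $\calF_\sigma$ corresponds to the direct image of $\Lambda$ under $\sigma\colon\pt\to\LS$, and is zero if the component does not occur in (L2). According to \cite{OA26} all components occur; we do not use this.

Let $\sigma$ be irreducible and $\calF=\calF_\sigma\neq0$. Then $\calF$ is compact and cuspidal, and every $\sigma$-eigensheaf is $E\otimes\calF$ for a complex of vector spaces $E$. The stack $\LS$ is smooth at $\sigma$, of dimension $2d_G$ and with finite stabilizer $\bar S$. Hence
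\begin{equation}\label{end}
\End\calF=\Lambda[\bar S]\ltimes\textstyle\bigwedge H^1(C,\gl_\sigma),\qquad T_W(s)=s\otimes s,\qquad T_W(\delta_v)=\delta_v\otimes1+1\otimes v.
\end{equation}
Here $s\in\bar S$, and $\delta_v$ is the class of the first order deformation $v\in H^1(C,\gl_\sigma)$. The sheaf $\calF^\vee=\bbD\calF$ is a $\sigma^\vee$-eigensheaf. Comparing endomorphisms shows that it is $\calF_{\sigma^\vee}$ up to a line.

\subsection{Serre duality}
Let $\tau\colon\End\calF\to\Lambda[-2d_G](-d_G)$ be the coefficient of $1\otimes\bigwedge^{\rm top}$ in \eqref{end}, normalized by the symplectic volume.
\begin{lem}\label{serre}
For every $\ell$-adic sheaf $Q$ on $\Bun_G$, the pairing $(\phi,b)\mapsto\tau(\phi\circ b)$ identifies $\Hom(Q,\calF)$ with $\Hom(\calF,Q)^*[-2d_G](-d_G)$.
\end{lem}
\begin{proof}
This holds for $Q=\calF$ by \eqref{end}. Since $\calF$ is compact, it holds on the cocomplete subcategory generated by $\calF$. It remains to treat the right orthogonal, so suppose $\Hom(\calF,Q)=0$.

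By adjunction and the eigenproperty, $\Hom(\calF,-)$ kills each term of the colimit in (L3). Thus $\Hom(\calF,\sP_\sigma Q)=0$. On the other hand,
\begin{equation}\label{proj}
\sP_\sigma Q=E\otimes\calF,\qquad E^*=\Hom(Q,\calF).
\end{equation}
So $\Hom(Q,\calF)=0$.
\end{proof}

\section{Deequivariantization}
\subsection{The Plancherel algebra}
Let $\iota\colon\Gr_H\to\Gr_G$ be the embedding, and put
\begin{equation*}
\sA_\hbar(W)=H^*_{H_\calO\rtimes\Gm}(\Gr_H,\iota^!\calS_W).
\end{equation*}
Convolution makes $A_\hbar=\sA_\hbar(\calO(\Gl))$ a graded algebra with $\Gl$-action, and $\sA_\hbar(W)=(A_\hbar\otimes W)^{\Gl}$. This is the Plancherel algebra of \cite{BZSV}.

For irreducible $W$, the orbit $\Gr_H^\lambda$ contributes in degrees $\ge\|\lambda\|$, all of a parity depending only on $W$. The degree $\|\lambda\|$ occurs exactly when $W=V_\lambda$, and then once. So $A_\hbar$ is free over $\Lambda[\hbar]$, its degree $0$ part is $\Lambda$, and its degree $1$ part is $V^*$. The last identification is given by the cycle class
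\begin{equation*}
a=\sum_\nu[\Gr_H^\nu]\in\sA_\hbar^1(V).
\end{equation*}

Put $A=A_\hbar/\hbar$. Its invariants are $A^{\Gl}=H^*_H(\pt)=\Lambda[\mathfrak t_H]^{W_H}$. The derived Satake equivalence \cite{BF08} gives a class $\mu\colon\calS_1\to\calS_{\gl}[2]$, whose image in $\sA^2_\hbar(\gl)$ is the moment map.

We use a theorem of Ginzburg \cite[\S2]{Gi25}. The algebra $A$ is a finitely generated commutative domain. As a graded Poisson algebra, it is the ring of functions on the smooth symplectic quasi-affine variety
\begin{equation*}
Y=(\Gl\times\mathfrak c_G)\times^{J_G}_{\mathfrak c_G}J_H.
\end{equation*}
Here $J_G\to\mathfrak c_G$ and $J_H\to\mathfrak c_H$ are the universal centralizers of the dual groups.

\subsection{Orbits on the flag variety}
The next lemma is based on the relation between $V$ and the colors of $G/H$, found in \cite{Sak13,SW22}. Call $\langle2\rho,\theta\rangle$ the height of a weight $\theta$ of $V$. It is odd, because $\dim\Gr_G^\nu$ is odd.
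\begin{lem}\label{colors}
\begin{enumerate}[itemsep=0pt]
\item The centralizer of $T_H$ in $G$ is a torus.
\item The $H$-stabilizer of a point of $G/B$ outside the open orbit contains a non-trivial torus.
\item There is a partial sum $V'$ of the $V_\nu$, stable under $\nu\mapsto-\nu$, with two properties. If $\nu$ occurs and $2\nu$ is a coroot of $G$, then $\nu$ is not $W_H$-conjugate to $-\nu$. The sum of the positive heights of the weights of $V'$ is at least $\langle2\rho,2\rho^\vee\rangle$.
\end{enumerate}
\end{lem}
\begin{proof}
There are finitely many $H$-orbits on $G/B$, and each has finitely many $T_H$-fixed points. This gives 1.

For a non-open orbit $O$, choose $\alpha$ such that the saturation of $O$ along $G/B\to G/P_\alpha$ has a dense orbit $O'\neq O$. The connected stabilizer of a fiber $\bbP^1$ fixes the points of that fiber lying in $O$. It contains the connected stabilizer of a point of $O'$, and it is $\Gm$ if $O'$ is open. Descending induction gives 2.

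For 3, fix $\alpha$ and let $\nu\colon\Gm\to H$ be the stabilizer of a generic fiber. It acts with tangent weights $-1$ and $1$ at two fixed points $B'$ and $B''$, which lie in different $H$-orbits. As a representation of $\nu$, the tangent space of $G/B$ at $B'$ is $\mathfrak h/\operatorname{Lie}\nu$ plus a line of weight $-1$. Therefore $\|\nu\|=1$, and the image $\theta'$ of $\nu$ in the Cartan quotient of $B'$ satisfies
\begin{equation*}
\langle\alpha,\theta'\rangle=\langle2\rho,\theta'\rangle=1.
\end{equation*}
The same holds for the image $\theta''=\alpha^\vee-\theta'$ of $-\nu$ at $B''$. Let $V'$ be the sum of the $V_{\pm\nu}$ arising in this way, each taken once.

If $2\theta'$ is a coroot, it is simple by its height, hence equal to $\alpha^\vee$. So this happens exactly when $\theta'=\theta''$. In that case, take an $H$-eigensection of a $G$-equivariant line bundle vanishing exactly on $\overline{HB'}$. The weights of $\nu$ on the fibers at $B'$ and $B''$ are opposite, and they are distinct because the bundle has positive degree on $\bbP^1$. The section does not vanish at $B''$, so its eigencharacter is non-trivial on $\nu$. Thus $\nu$ is not conjugate to $-\nu$.

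In all cases, $V'$ has at least two weights $\theta$, with multiplicity, satisfying $\langle\alpha,\theta\rangle=\langle2\rho,\theta\rangle=1$. Let $\Sigma$ be the sum of the weights of positive height. Since $V'$ is minuscule, all other weights cancel in $\langle\alpha,\Sigma\rangle$ under $s_\alpha$. So $\Sigma-2\rho^\vee$ is dominant, which proves 3.
\end{proof}

\subsection{The algebra structure}
Let $\varpi\in(V\otimes V)^{\Gl}$ be the Poisson bracket on $A^1=V^*$.
\begin{prop}\label{planch}
The tensor $\varpi$ is non-degenerate, $V=V'$, and $A=\Lambda[V]$. If $V$ is irreducible, then $\varpi$ is, up to sign, the fundamental class of the central fiber of the convolution $\Gr_G^\nu\mathbin{\widetilde\times}\Gr_G^\nu\to\Gr_G$.
\end{prop}
\begin{proof}
\emph{Step 1: localization.} Let $x\in\mathfrak t_H$ be regular in $\mathfrak g$. Localization and the weight functors identify the specialization of $H^*_{T_H}(\Gr_G,\calS_W)$ at $x$ with $W$, compatibly with convolution \cite{BF08}. Forgetting supports therefore gives a point $y_x\in\Spec A$. By the localization formula for $[\Gr_H^\nu]$,
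\begin{equation*}
a(y_x)=\sum_{\|\nu\|=1}c_\nu(x)v_\nu,\qquad
c_\nu=\pm\prod_{\alpha\in\Phi_G^+,\ \alpha(\nu)=1}\alpha\ \Big/\prod_{\beta\in\Phi_H,\ \beta(\nu)=1}\beta.
\end{equation*}
Here $v_\nu$ is the Mirkovi\'c--Vilonen vector of weight $\nu$, in the summand indexed by $W_H\nu$.

For $\varphi\in\Lambda[\mathfrak t_H]^{W_H}$, the left and right actions on the fixed point $\nu$ are $\varphi(x)$ and $\varphi(x\pm\hbar\nu)$. Hence
\begin{equation}\label{bracket}
\{\varphi,a\}(y_x)=\pm\sum_\nu(\partial_\nu\varphi)(x)\,c_\nu(x)v_\nu.
\end{equation}

\emph{Step 2: a limit point.} Fix $\nu$, and let $2\rho_\nu$ be the sum of the positive roots of $G$ vanishing on $\nu$. Put $x=\nu+\epsilon^2x_1$ with $x_1$ generic. Counting roots, $c_{\nu'}(x)$ has order $\langle2\rho_\nu,\nu'\rangle+k$ in $\epsilon$, where
\begin{equation*}
k=\#\{\alpha\in\Phi_G^+:\alpha(\nu)=0\ne\alpha(\nu')\}-2\,\#\{\beta\in\Phi_H^+:\beta(\nu)=0\ne\beta(\nu')\}.
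\end{equation*}
All roots take values in $\{0,\pm1\}$ on $\nu$ and $\nu'$, so
\begin{equation*}
\|\nu+\nu'\|+\|\nu-\nu'\|=2+2k.
\end{equation*}
Both terms on the left are even, and they are positive if $\nu'\neq\pm\nu$. In that case $k\ge1$. As $\epsilon\to0$ we obtain
\begin{equation*}
2\rho_\nu(\epsilon)^{-1}\,a(y_x)\longrightarrow v=\pm v_\nu\pm v_{-\nu}.
\end{equation*}

Let $\nu$ occur in $V'$. There is a homogeneous invariant $R$ on $V'$, of positive degree, with $R(v)\ne0$. If $\nu$ is not conjugate to $-\nu$, take the pairing of $V_\nu$ with $V_{-\nu}$. Otherwise $V_\nu$ is symplectic and $2\nu$ is not a coroot. The moment map of $V_\nu$ then sends $v$ to a non-zero multiple of $\nu$, and we take its square under the Killing form.

The invariant $\varphi=R(a)$ is homogeneous with $\varphi(\nu)=R(v)$. So $\partial_\nu\varphi(\nu)\ne0$ by Euler's identity.

\emph{Step 3: non-degeneracy on $V'$.} If the bracket on $V'^*$ had a radical, there would be a non-zero equivariant map $\mathrm{pr}\colon V'\to W$ such that $\mathrm{pr}(a)$ commutes with $V'^*$. Choose $\nu$ with $\mathrm{pr}(v_\nu)\ne0$, and $\varphi$ as in Step 2. Then $\{\varphi,\mathrm{pr}(a)\}=0$, which contradicts the weight $\nu$ component of \eqref{bracket}.

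It follows that $A=\Lambda[V']\otimes A'$, where $A'$ is the Poisson centralizer of $V'^*$. Also, the Poisson map of symplectic varieties $Y\to V'$ is a submersion.

\emph{Step 4: dimension.} Let $y_0\in Y$ be given by the units of $\Gl$ and $J_H$ over $0\in\mathfrak c_H$. It is fixed by the grading twisted by $2\rho$. As a graded space,
\begin{equation*}
T_{y_0}Y=\gl-\operatorname{Lie}J_{G,0}+\operatorname{Lie}J_{H,0}+\mathfrak c_H.
\end{equation*}
After subtracting $1$, its weights are $\pm1,\pm3,\dots,\pm(2m-1)$ for each exponent $m$ of $G$, and $\pm(2m'+1)$ for each exponent $m'$ of $H$. The corresponding weights of the quotient $V'$ are the heights.

By Definition \ref{st}(a), $\dim H=|\Phi_G^+|=\sum m$. So the positive weights of $T_{y_0}Y$ add up to
\begin{equation*}
\sum m^2+\dim H=\sum m(m+1)=\langle2\rho,2\rho^\vee\rangle.
\end{equation*}
Lemma \ref{colors} now forces $T_{y_0}Y=V'$. The domain $A'$ then has transcendence degree zero, so $A'=\Lambda$ and $V=V'$.

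\emph{Step 5: normalization.} Let $V$ be irreducible, with coordinates $z_\theta$ dual to the $v_\theta$. On the plane spanned by $v_{\pm\nu}$, the invariant $R$ is a multiple of $(z_\nu z_{-\nu})^j$, where $j=\deg\varphi$. The limit of \eqref{bracket} gives $\{R,z_\nu\}(v)=\pm jR(v)z_\nu(v)$. Therefore
\begin{equation*}
\{z_{-\nu},z_\nu\}=\pm z_\nu(v)z_{-\nu}(v)=\pm1.
\end{equation*}
By localization, the class of the central fiber is $\sum\pm v_\theta\otimes v_{-\theta}$. Both tensors are invariant, so they agree up to sign.
\end{proof}

\begin{cor}
If $\sigma$ is irreducible, then $H^0(C,V_\sigma)=H^2(C,V_\sigma)=0$.
\end{cor}
\begin{proof}
Let $v$ be fixed by the monodromy. Then $\mu(v)\in H^0(C,\gl_\sigma)=0$. Since $\Lambda[V]^{\Gl}=H^*_H(\pt)$ is finite over $H^*_G(\pt)$, the vector $v$ is unstable. By Kempf's theorem, the stabilizer of a non-zero unstable vector lies in a proper parabolic. So $v=0$, and $H^2$ vanishes by duality.
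\end{proof}

\subsection{The Clifford action}
The construction in this subsection is that of \cite{BZSV,LW25}. Define $\sA_I(W)$ like $\sA_\hbar(W)$, using the Beilinson--Drinfeld Grassmannians over $C^I$. There is a map $\sA_\hbar(W)\to\sA_{\{1\}}(W)$ sending $\hbar$ to $\pm c_1(T_C)$.

A class in $\sA_I^j(W)$ is a morphism from $\iota^*\calS_W$ to the relative dualizing complex of $\Gr_H$, shifted by $j$. Restricting to $H$-modifications and integrating against this class gives a morphism
\begin{equation}\label{corr}
T_{W^*}\calP\to\calP\boxtimes\Lambda_{C^I}[j].
\end{equation}
Convolution of classes corresponds to composition.

\begin{lem}\label{comm}
Over $C^2$, the convolutions of $a$ with $a$ in the two orders differ by $\pm\Delta_*\varpi$. The convolutions of $\mu$ with $\mathrm{id}_{\calS_W}$ in the two orders differ by $\pm\Delta_*$ of the coaction $W\to W\otimes\gl$.
\end{lem}
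\begin{proof}
In each case the two classes have degree $2$ and agree off the diagonal. The Satake sheaves are locally acyclic over $C^2$. So the Gysin sequence writes the difference as $\Delta_*\Omega$, with $\Omega$ of degree $0$, that is, an invariant tensor.

Its restriction to the diagonal is $c_1(T_C)\Omega$. This determines $\Omega$, because $g\ge2$. The same restriction is the image of the commutator in the loop equivariant theory. In the first case that commutator is $\hbar\varpi$. In the second it is $\hbar$ times the coaction, since $\calS_W$ corresponds to the bimodule $U_\hbar(\gl)\otimes W$ \cite{BF08}.
\end{proof}

\begin{prop}\label{cliff}
Let $\calF$ be an eigensheaf whose eigenvalue satisfies $H^0(C,V_\sigma)=0$. Then $\Cl(M)$ acts on $\Hom(\calP,\calF)$ and $\Hom(\calF,\calP)$ by operators of degree $0$. The action is compatible with Frobenius and with automorphisms of $\sigma$.
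\end{prop}
\begin{proof}
Since $R\Gamma(C,V_\sigma)[1](\frac12)=M$, the morphism \eqref{corr} for $a$ gives operators $\alpha_m$ of degree $0$, linear in $m\in M$. By Lemma \ref{comm},
\begin{equation*}
\alpha_m\alpha_{m'}+\alpha_{m'}\alpha_m=\pm(m,m'),
\end{equation*}
where the form is given by $\varpi$ and the cup product. The left side is the anticommutator because this form is symmetric. The compatibilities hold because $a$ is a cycle class defined over the ground field.
\end{proof}

\section{Examples}\label{examples}
Condition (a) is known for the following pairs \cite{Sak13,WZ21}. Conditions (b) and (c) are read off from the formula for $\|\lambda\|$.
\begin{itemize}[itemsep=1pt]
\item $G=\SO_n\times\SO_{n+1}$, $H=\SO_n$, $n\ge3$. Here $\|\lambda\|=\sum|\lambda_i|$ and $V=\std\otimes\std$. In Tamagawa measures, Theorem \ref{main} is the formula of \cite{II10} with the constant $|S_\sigma|^{-1}$.
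\item $G=\PGL_n\times\PGL_{n+1}$, $H=\GL_n$. Again $\|\lambda\|=\sum|\lambda_i|$, and $V$ is $\std\otimes\std$ plus its dual. Here Theorem \ref{main} is classical.
\item $G=\PGSp_6\times\PGSp_4$, $H=\mathrm G(\mathrm{Sp}_4\times\mathrm{Sp}_2)/\Gm$. A cocharacter is $(x_1,x_2;y)$, with all entries in $\bbZ$ or all in $\frac12+\bbZ$. Then $\|\lambda\|=2\sum_i\max(|x_i|,|y|)-2|y|$, and $V=\mathrm{spin}_7\otimes\mathrm{spin}_5$.
\item $G=\PGL_4\times\PGL_2$, $H=(\GL_2\times\GL_2)/\Gm$, with the first $\GL_2$ mapping onto $\PGL_2$. Then $\|(x;y)\|=\sum_{i,j}|x_i-y_j|-|y_1-y_2|$, and $V=(\wedge^2\std_4\otimes\std_2)\oplus\std_4\oplus\std_4^*$.
\end{itemize}
In the last two cases, Theorem \ref{main} is the unramified function field form of the conjectures of \cite{WZ21}. Theorem \ref{GZ} applies to the first and third cases.

\section{Localization}
In this section we prove Theorem \ref{spinor} for D-modules over $\bbC$.

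Let $\LS^\circ$ be the open substack where $H^0(C,\gl_\sigma)$ has no non-zero nilpotent element. On it $\IndCoh_\Nilp=\QCoh$. For a map $\Spec R\to\LS^\circ$, let $\calF_R$ correspond to the direct image of the structure sheaf. Then $\Pi(\calF_R)$ is the $R$-linear dual of the pullback of $\bbL(\calP)$.

Fix a $T^\vee$-local system $\chi$ with Zariski dense monodromy. It is a point of $\LS^\circ$, and $H^0(C,V_\chi)=0$.

\subsection{Truncation}
\begin{lem}\label{trunc}
There is a bounded above complex $\calG$ on $\LS^\circ$, with coherent cohomology, such that $\Pi(\calF_R)=\Hom_R(\calG|_R,R)$ whenever $\Spec R$ maps to the irreducible locus or is the point $\chi$.
\end{lem}
\begin{proof}
Let $\calU\subset\Bun_H$ be a large quasi-compact open union of Harder--Narasimhan strata. Put $\calG=\bbL(\pi_!\Lambda_\calU)|_{\LS^\circ}$. Smooth covers of $\calU$ by schemes, with highly acyclic fibers, approximate $\pi_!\Lambda_\calU$ by compact objects up to arbitrarily negative degrees. By (L1), $\calG$ is bounded above with coherent cohomology.

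On the irreducible locus $\calF_R$ is cuspidal, so the truncation does not change its period. It remains to show $\Hom(\pi_!\Lambda_N,\calF_\chi)=0$ for all but finitely many strata $N$.

Let $\kappa$ be the slope of $N$. Write it as a non-negative combination of the integral generators of the rays of a chamber cut out by $\Phi_G$ in $\mathfrak t_H$. For all but finitely many $N$, some generator $\lambda$ has coefficient greater than $2g-2$. Then $\alpha(\lambda)>0$ implies $\alpha(\kappa)>2g-2$.

Let $P\subset G$ be the parabolic of $\lambda$, with Levi factor $L$. The canonical parabolic $P_H$ of $N$ lies in $P$. Let $N'$ be the stack of $(P_H\cap L)$-bundles whose Levi bundle is semistable of slope $\kappa$. By the slope inequality, $N\to N'$ is a unipotent gerbe, and so is $\Bun_P\to\Bun_L$ over the image of $N'$. Up to a shift, the space in question is therefore $\Hom(Q',\CT_*\calF_\chi)$, where $Q'$ is the $!$-direct image of $\Lambda_{N'}$.

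The sheaf $Q'$ is equivariant under $\mathrm{Pic}^0$, acting through $\lambda$. So it is supported where the rank one local system $\lambda\circ\sigma_L$ is trivial. By (L1), $\CT_*\calF_\chi$ is supported where $\lambda\circ\sigma_L$ is one of the non-trivial local systems $w\lambda\circ\chi$. Hence the space vanishes.
\end{proof}

\subsection{The Eisenstein point}
\begin{prop}\label{eis}
$\Pi(\calF_\chi)$ is concentrated in one degree and has dimension $2^{(g-1)\dim V}$.
\end{prop}
\begin{proof}
Let $\Bun_B^e$ be the locus where the bundle associated with $\mathfrak g/\mathfrak b$ has degree $e$. Let $L_\chi$ be the character sheaf of $\chi$ on $\Bun_T$. For holonomic $Q$, put
\begin{equation*}
c_e(Q)=R\Gamma_c(\Bun_B^e,Q\otimes L_\chi^{-1}).
\end{equation*}
The fiber $\bbA=\mathsf q^{-1}(\chi)$ is an affine space, contracted to $\chi$ by $2\rho$ or its inverse. By (L1), $c_e(Q)$ is the weight $e-e_0$ part of $R\Gamma(\bbA,\bbL Q)$, up to shifts. The constant $e_0$ and the sign of the grading do not depend on $Q$.

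We find them from the vacuum Poincar\'e sheaf. Only the open Bruhat cell contributes to its constant term. The first contribution comes from everywhere transversal reductions, in degree $(2g-2)\langle2\rho,\rho^\vee\rangle$. So $e_0$ is this number, and $\calO(\bbA)$ is positively graded.

Now take $Q=\calP$. Then $c_e$ is the cohomology of $L_\chi^{-1}$ on the stack of maps $C\to H\backslash G/B$ of degree $e$. Stratify this stack by the orbit $O$ containing the generic point, and by the length of the divisor $D$ of points not mapping to $O$.

Suppose $O$ is not open. By Lemma \ref{colors}, its stabilizer $S$ has a cocharacter $\lambda\ne0$. Fix $D$. Away from $D$ the map is an $S$-bundle, which we may modify at a point $x\in C\setminus D$ by the double coset of $\lambda(t)$, as in \cite{GN10}. Since $S\subset B$, both projections of this correspondence are affine space bundles, and the $T$-bundle changes by $\lambda(x)$. So the cohomology in one multidegree, tensored with $\lambda\circ\chi$, is isomorphic to a constant complex on $C\setminus D$. As $\lambda\circ\chi$ is non-trivial, this cohomology vanishes.

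Suppose $O$ is open. The determinant of $\mathfrak h\otimes\calO\to T_{G/B}$ is an invariant section of $\det T_{G/B}$, vanishing exactly off $O$. So $e\ge0$, and for $e=0$ there is only the constant map to $O/H=\pt$.

Thus $R\Gamma(\bbA,\bbL\calP)$ has weights $\ge-e_0$, and its weight $-e_0$ part is a line. By the Koszul complex, the same holds for the fiber of $\bbL\calP$ at $\chi$. Applying this to $w_0\chi$ as well, we see that the weights of $\Pi(\calF_\chi)$ lie in $[-e_0,e_0]$, with a line at each end.

By Proposition \ref{cliff}, $\Pi(\calF_\chi)=\bigwedge M^+\otimes E$. Here $M^+$ is the sum of the spaces $H^1(C,\theta\circ\chi)$ over the weights $\theta$ of positive height, and $E$ is the space of vacuum vectors. Each of these summands has dimension $2g-2$. By Lemma \ref{colors}, the extreme weights of $\bigwedge M^+$ differ by at least $2e_0$. So $E$ has a single weight, and it is a line.
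\end{proof}

\subsection{Constancy of the rank}
\begin{prop}\label{const}
The cohomology sheaves of $\calG$ are locally free on the irreducible locus.
\end{prop}
\begin{proof}
This locus is a smooth Deligne--Mumford stack. Take an \'etale chart $\Spec R$, with family $\sigma$ and tangent module $\Theta=H^1(C,\gl_\sigma)$, which we may assume free. We work $R$-linearly with $\calF=\calF_R$.

A non-central automorphism of a local system acts non-trivially and symplectically on the tangent space. Its fixed locus therefore has codimension at least $2$, and it does not contribute to $\End_R\calF$ in degrees $\le1$. With $Z$ the center of $\Gl$, we get
\begin{equation*}
\End^0_R\calF=R[Z],\qquad\End^1_R\calF=R[Z]\otimes_R\Theta,
\end{equation*}
the second module being generated by the deformation classes $\delta_v$.

The class $\mu$ gives a morphism $\eta\colon\calF\boxtimes\Lambda_C\to\calF\boxtimes\gl_\sigma[2]$. Since $R\Gamma(C,\gl_\sigma)=\Theta[-1]$, we can write $\eta=\sum\eta_i\otimes v_i$, with $v_i$ a basis of $\Theta$ and $\eta_i\in\End^1_R\calF$.

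Apply Lemma \ref{comm} with $W=\gl$. It says that $T_W(\eta)-\eta\otimes1_W$ is $\pm\Delta_*$ of the Casimir element. Project $\End W$ to $\gl$, killing the scalars. By the last formula of \eqref{end}, the projection of $T_W(\delta_v)$ is $v$. Hence $\eta_i=\pm\delta_{v_i^*}$, where $v_i^*$ is the dual basis for the cup product.

By Proposition \ref{planch}, $\mu\in\sA^2_\hbar(\gl)$ is the image of $a\cdot a$ under an equivariant map $V\otimes V\to\gl$. So its action on $\Pi(\calF)$ factors through the cup product
\begin{equation*}
R\Gamma(C,V_\sigma)^{\otimes2}=M^{\otimes2}[-2]\to\Theta[-1].
\end{equation*}
This map is zero because $M$ is projective. Thus every $\delta_v$ acts by zero on $\Pi(\calF)$.

Localize at a closed point, and represent $\Pi(\calF)$ by a minimal complex of finite free modules with differential $d$. The class $\delta_v$ acts by the Atiyah class $v(d)$, which is therefore null-homotopic. So the proper ideal generated by the entries of $d$ is stable under all derivations. In characteristic zero it must vanish.
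\end{proof}

\begin{proof}[Proof of Theorem \ref{spinor} over $\bbC$]
The liftable local systems form an irreducible set \cite{Li93}, which contains $\chi$. By Lemma \ref{trunc} and Proposition \ref{eis}, over the local ring at $\chi$ the complex $\calG$ is a shifted free module of rank $2^{(g-1)\dim V}$. By Proposition \ref{const}, the same holds at every irreducible liftable $\sigma$. This rank is $2^{\dim M/2}$, the dimension of the irreducible Clifford module.
\end{proof}

\section{The boundary}
\subsection{Compactification}
Put $X=G/H$, first in characteristic zero. By Definition \ref{st}(a), every simple root is a spherical root, so the valuation cone is a Weyl chamber. Since $X$ is affine, it has a smooth projective toroidal completion $\bar X$ with a very ample divisor whose support is the boundary. Let $\tilde X\subset E$ be the affine cone, and $t$ the invariant coordinate with $X=\{t=1\}$. We need two properties.
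\begin{enumerate}[label=(B\arabic*),itemsep=1pt]
\item Every boundary orbit is $G\times^PO_L$ for a proper parabolic $P=LU_P$. Here $O_L$ is an $L$-orbit in $\bbP(E_P)$, and $E_P\subset E$ is a $P$-stable subspace. The group $U_P$ acts trivially on $E_P$, and a central cocharacter of $L$ that contracts $U_P$ acts on it by scalars.
\item There is a smooth equivariant closed subgroup scheme $\calH\subset G\times\bar X$ which fixes the points of the cone, and whose fibers over $O_L$ contain $U_P$.
\end{enumerate}

For (B1), we use the local structure theorem \cite{Br07}. The orbit contains a point $y=\lim_{z\to0}\lambda(z)x_0$, where $Bx_0$ is open and $\lambda\ne0$ is dominant. The set $By$ is open in $Gy$, and the unipotent radical of $B$ acts freely on it. Let $E_P$ be the lowest weight space of $\lambda$, and $P$ the parabolic opposite to that of $\lambda$. Since $Bx_0$ spans $E$, we have $y\in\bbP(E_P)$, and $(B\cap L)y$ is dense in $Ly$. So the map of homogeneous spaces $G\times^PLy\to Gy$ is birational, hence an isomorphism.

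For (B2), take the part of the stabilizer acting trivially on the line bundles of the boundary divisors. It is smooth because $\bar X$ is log homogeneous \cite{Br07}.

These data spread out over a smooth finitely generated $\bbZ$-algebra. For $p$ large, they therefore exist over the Witt vectors of $k=\overline{\mathbb F}_p$. This condition, together with those in (L2)--(L5), defines $p_0$.

Lift $C$ to the Witt vectors. Let $\overline\Bun_H$ classify a $G$-bundle with a non-zero section $s$ of the associated $\tilde X$-bundle, up to a scalar. The map $\bar\pi\colon\overline\Bun_H\to\Bun_G$ is proper. The function $t(s)$ is constant along $C$, and its non-vanishing locus is $j\colon\Bun_H\to\overline\Bun_H$. Let $\partial$ be the complement in the special fiber.

\subsection{Cleanness}
\begin{prop}\label{clean}
Let $\calF$ be a cuspidal constructible sheaf over $k$. Let $K$ be $j_*\Lambda$ on the special fiber, or the nearby cycles $\Psi(j_!\Lambda)$. Then $R\Gamma_c(\partial,K\otimes\bar\pi^*\calF)=0$.
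\end{prop}
\begin{proof}
We may work over a quasi-compact open substack of $\Bun_G$. A section lying generically in $G\times^PO_L$ determines a reduction to $P$. It is then a section of the bundle with fiber $E_P$, which depends only on the induced $L$-bundle.

Fixing the orbit and the degree of the reduction gives a finite stratification of $\partial$. As for Harder--Narasimhan strata, properness of Drinfeld's compactification shows that the strata are locally closed. It also shows that each is universally homeomorphic to a stack $\Bun_P\times_{\Bun_L}N_L$, where $N_L$ classifies the $L$-bundle and the section.

Let $\Phi$ be a fiber of this stack over $N_L$. Cuspidality says $R\Gamma_c(\Phi,\calF)=0$. So it suffices to show that the cohomology sheaves of $K|_\Phi$ are constant.

The cocharacter in (B1) extends to an action of the monoid $\bbA^1$ contracting $\Phi$ to a point. The map $\Phi\to\partial$ is invariant under $\Gm\subset\bbA^1$. Since $\Phi$ is smooth, a lisse sheaf invariant under this action is constant. We are reduced to showing that $\gamma^*K$ is constant, where $\gamma\colon\Spec k[[y]]\to\Phi$ is the completion of a smooth chart at a closed point $m$, and $y=(y_1,\dots,y_n)$. We check this with finite coefficients.

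Choose a point of $C$ at which $s$ is non-zero and lies over $O_L$. Lift it to the Witt vectors, with local coordinate $z$. The complement of this point is affine. So $\gamma$ is obtained from $m$ by regluing, using a compatible system of elements
\begin{equation*}
u\in U_P\big((k[y]/(y)^N)((z))\big),\qquad u\equiv1\pmod y.
\end{equation*}

Let $(R,\mathfrak m)$ be the complete local ring at $m$ of a smooth chart of $\overline\Bun_H$. Pull $\calH$ back by the universal section to the punctured discs over the Artinian quotients of $R[[y]]$. It is smooth, and it contains $U_P$ modulo $\mathfrak m$. So it has a compatible system of sections $h$ with $h\equiv1$ modulo $y$ and $h\equiv u$ modulo $\mathfrak m$.

Reglue the universal bundle by $h$. The section $s$ survives, with the same value of $t$. Lifting to the chart, we get a local homomorphism $\phi\colon R\to R[[y]]$ with three properties: it is the identity modulo $y$, it induces $\gamma$ modulo $\mathfrak m$, and $\phi(t)$ is a unit multiple of $t$.

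Thus $\phi$ extends to an automorphism of $R[[y]]$ over the Witt vectors which preserves the ideal $(t)$. Both $j_*$ and $\Psi$ commute with regular base change, by Popescu's theorem and smooth base change. So the pullback of $K$ along the inclusion $R\subset R[[y]]$ is invariant under this automorphism. In other words, it agrees with the pullback along $\phi$. Setting $\mathfrak m=0$ shows that $\gamma^*K$ is constant.
\end{proof}

Let $\calP_0$ be the period sheaf on the geometric generic fiber of the lift.
\begin{cor}\label{compare}
For $\calF=\calF_\sigma$ with $\sigma$ irreducible, the maps $\calP\to\pi_*\Lambda$ and $\calP\to\Psi\calP_0$ induce isomorphisms on $\Hom(-,\calF)$ and on $\Hom(\calF,-)$.
\end{cor}
\begin{proof}
Each cone is $\bar\pi_*(K|_\partial)$. Apply Proposition \ref{clean} to $\calF^\vee$, and then Lemma \ref{serre}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spinor} over $k$]
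The local system $\sigma$ extends to the lift of $C$, and it stays irreducible and liftable on the geometric generic fiber. Let $\calF_0$ be its eigensheaf there.

By (L3) and (L4), $\Psi$ commutes with $\sP_\sigma$. Both $\calF_0$ and $\calF_\sigma$ are obtained by applying $\sP_\sigma$ to the vacuum Poincar\'e sheaf, up to a shift, so $\Psi\calF_0=\calF_\sigma$. Applying \eqref{proj} to $\calP_0$ and $\Psi\calP_0$, and then Corollary \ref{compare}, gives
\begin{equation*}
\Hom(\calP_0,\calF_0)\cong\Hom(\Psi\calP_0,\calF_\sigma)\cong\Pi(\calF_\sigma).
\end{equation*}

Identify both the ground field of the generic fiber and $\overline{\mathbb Q}_\ell$ with $\bbC$. Riemann--Hilbert takes $\calF_0$ to a D-module eigensheaf with the same endomorphisms, hence to a shift of the de Rham $\calF_\sigma$. So $\Pi(\calF_\sigma)$ lies in one degree and has dimension $2^{\dim M/2}$. Proposition \ref{cliff} finishes the proof.
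\end{proof}

\section{Traces of Frobenius}
\subsection{The central value}
\begin{proof}[Proof of Theorem \ref{main}]
By (L5), we may take $f$ and $f^\vee$ to be the trace functions of $\calF=\calF_\sigma$ and $\calF^\vee$. We use the trace formula for stacks \cite{Sun12}.

The space $R\Gamma_c(\Bun_G,\calF\otimes\calF^\vee)$ is dual to $\End\calF$. In \eqref{end}, Frobenius permutes the elements of $\bar S$, with fixed set $S_\sigma$. Hence
\begin{equation*}
\langle f,f^\vee\rangle=|S_\sigma|\det\big(1-\Fr^{-1}\mid H^1(C,\gl_\sigma)\big)=|S_\sigma|\,L(1,\sigma,\Ad).
\end{equation*}
This is non-zero because $\sigma$ is pure of weight zero.

Put $e=d_G-d_H$. Corollary \ref{compare} and Lemma \ref{serre} give Frobenius equivariant isomorphisms
\begin{equation}\label{dual}
\Pi(\calF^\vee)=\Hom(\calF,\pi_*\Lambda)[2d_H](d_H)\cong\Hom(\calF,\calP)[2d_H](d_H)\cong\Pi(\calF)^*[-2e](-e).
\end{equation}
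Therefore
\begin{equation*}
P_H(f^\vee)=\str(\Fr\mid\Pi(\calF)^*),\qquad P_H(f)=q^{-e}\str(\Fr\mid\Pi(\calF)).
\end{equation*}
By Theorem \ref{spinor}, $\End\Pi(\calF)=\Cl(M)\cong\bigwedge M$ as Frobenius modules, in degree $0$. So
\begin{equation*}
P_H(f)P_H(f^\vee)=q^{-e}\det(1+\Fr\mid M)=q^{-e}L(\tfrac12,\sigma,V).
\end{equation*}

Finally, the spinor module has an invariant bilinear form, unique up to a scalar. So $\Pi(\calF)^*$ is a twist of $\Pi(\calF)$ by a character of Frobenius, and the two periods vanish simultaneously.
\end{proof}

\subsection{Special cycles}\label{shtukas}
In this subsection $H\subset G$ is any connected reductive subgroup, and $\nu$ is a cocharacter of $H$ which is minuscule for $G$. We assume $\Hom(\calF,\calP)$ is finite dimensional.

Let $\Hk_G$ classify chains of $r$ modifications of type $\nu$, with first and last bundles $h_0$ and $h_r$. Then $\Sht_G$ is the pullback of the diagonal along $c=(\Fr\circ h_0,h_r)$. Put $n=\dim\Sht_H$ and $\sT=h_{r*}h_0^*[2n](n)$. Integration over $\Hk_H$ gives $\alpha\colon\sT\calP\to\calP$.

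We use the following result of Wang \cite{Wa25}, which rests on the method of contracting correspondences of \cite{Va07}. The class of $\Sht_H$ in the Borel--Moore homology of $\Sht_G$ is the Lefschetz--Verdier trace of $\alpha$ composed with Frobenius. That is, it is the composite
\begin{equation}\label{LV}
c^*\Delta_!\Lambda\xrightarrow{\ \mathrm{coev}\ }c^*(\calP\boxtimes\bbD\calP)\xrightarrow{\ \alpha\ }\omega_{\Hk_G}[-2n](-n).
\end{equation}

Write $\sT\calF=N\otimes\calF$. For $m\in H^0(N)$, define an operator on $\Hom(\calF,\calP)$ by $\alpha_m(b)=\alpha\circ\sT(b)\circ m$.

View $\tau$ as a class $\gamma\in H^{-2d_G}_c(\calF\otimes\calF^\vee)(-d_G)$. Apply Lemma \ref{serre} to $G\times G$ and $Q=\Delta_!\Lambda$. Then $\gamma$ corresponds to a morphism
\begin{equation*}
u\colon\calF\boxtimes\calF^\vee\to\Delta_!\Lambda[2d_G](d_G).
\end{equation*}
The class $m\otimes\gamma$ lies in $H_c^*(\Hk_G,h_0^*\calF\otimes h_r^*\calF^\vee)$. Applying the Weil structure of $\calF$ and then $c^*u$, we get
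\begin{equation*}
\xi(m)\in H_c^{2n}(\Sht_G)(n).
\end{equation*}
We define $\mathbb H_\sigma$ to be the image of $\xi$. The group $S_\sigma$ preserves $\gamma$, $u$ and the Weil structure, so $\xi$ factors through the $S_\sigma$-coinvariants.

\begin{remark}\normalfont
The map $\xi$ is the contribution of the point $\sigma$ to the spectral description of the cohomology of shtukas in \cite{AGKRRV3}. Thus $\mathbb H_\sigma$ is the usual isotypic part, up to the convention exchanging $\sigma$ and $\sigma^\vee$. The proofs below use only the definition.
\end{remark}

\begin{lem}\label{lefschetz}
We have $\int_{\Sht_H}\xi(m)=\str\big(\alpha_m\circ\Fr\mid\Hom(\calF,\calP)\big)$. The transpose of $\alpha_m$ under Lemma \ref{serre} sends $\phi\in\Hom(\calP,\calF)$ to the value at $m$ of the map $\calP\to N^*\otimes\calF$ adjoint to $\phi\circ\alpha$.
\end{lem}
\begin{proof}
Convolving $u$ with a sheaf $Q$ gives a natural map $R\Gamma_c(\calF^\vee\otimes Q)\to\Hom(\calF,Q)[2d_G](d_G)$. By the definition of $u$, for $Q=\calF$ it sends $\gamma$ to the identity. By naturality it sends $b(\gamma)$ to $b$, for any $b\colon\calF\to Q$.

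By the K\"unneth formula, write $\mathrm{coev}\circ u=\sum b_i\boxtimes\bbD\phi_i$, with $b_i\colon\calF\to\calP$ and $\phi_i\colon\calP\to\calF$. Convolving with $Q=\calP$ gives $b=\sum b_i\,\tau(\phi_i\circ b)$. So $b_i$ and $\phi_i$ may be taken to be dual bases. Substituting in \eqref{LV},
\begin{equation*}
\int_{\Sht_H}\xi(m)=\sum_i(-1)^{\deg b_i}\,\tau\big(\phi_i\circ\alpha_m\Fr(b_i)\big).
\end{equation*}
This is the first assertion.

For the second, the adjunction $\Hom(\sT\calF,\calF)\cong\Hom(\calF,N^*\otimes\calF)$ is an automorphism of $N^*\otimes\End\calF$. By \eqref{end}, on the summand indexed by $s\in\bar S$ it is the action of $s^{\pm1}$ on $N^*$, plus terms that lower the exterior degree. So it commutes with $1\otimes\tau$.
\end{proof}

\subsection{Higher derivatives}
\begin{proof}[Proof of Theorem \ref{GZ}]
Now $(G,H)$ is strongly tempered and $V$ is irreducible. Let $\sT_1$ be the functor $\sT$ for one leg. Since $\|\nu\|=1$, it commutes with $\bbD$, and reversing modifications makes it self-adjoint. We have $\sT_1\calF=M\otimes\calF$, with $M$ in degree $0$.

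The counit $\sT_1^2\to\mathrm{id}$ is given by the central fiber of the convolution. It defines a symmetric form $(\ ,\ )$ on $M$, which we use to write $\sT_1\calF^\vee=M^*\otimes\calF^\vee=M\otimes\calF^\vee$. By Propositions \ref{planch} and \ref{cliff},
\begin{equation}\label{rel}
\alpha_m\alpha_{m'}+\alpha_{m'}\alpha_m=\varepsilon\,(m,m'),\qquad\varepsilon=\pm1.
\end{equation}

We first compute the cup product. Apply Lemma \ref{lefschetz} to $G\subset G\times G$, the sheaf $\calF\boxtimes\calF^\vee$ and the class $m\cup m'$, where $m,m'\in M^{\otimes r}$. Here $\Hom(\Delta_!\Lambda,\calF\boxtimes\calF^\vee)=\End\calF$, and the transposed operator is $\phi\mapsto(\sT_1^r(\phi)m,m')$. Since $R\Gamma(C,V_\sigma)$ lies in one degree, \eqref{end} shows that this is the scalar $(sm,m')$ on the summand indexed by $s$. Hence
\begin{equation}\label{cup}
\xi(m)\cdot\xi^\vee(m')=q^{2d_G}L(1,\sigma,\Ad)\sum_{s\in S_\sigma}(sm,m'),
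\end{equation}
where $\xi^\vee$ is the map for $\calF^\vee$. So $\mathbb H_\sigma\cong(M^{\otimes r})^{S_\sigma}$, and the pairing is perfect.

Next put $\mathbb S=\Hom(\calF,\calP)$ and $\mathbb S^\vee=\Hom(\calF^\vee,\calP)$. By \eqref{dual} there is a perfect pairing
\begin{equation*}
\mathbb S\otimes\mathbb S^\vee\to\Lambda[-2d_G-2d_H](-d_G-d_H).
\end{equation*}
It is induced by Lemma \ref{serre} and the natural map $\calP\to\pi_*\Lambda=\bbD\calP[-2d_H](-d_H)$.

Composing $\alpha$ with this natural map gives integration over the one-leg stack $\Hk_H$, which is invariant under reversing modifications. So the map $\mathbb S^\vee\to\Hom(\calP,\calF)$ takes $\alpha_m$ to the operator described in Lemma \ref{lefschetz}. Thus the operators $\alpha_m$ on $\mathbb S$ and on $\mathbb S^\vee$ are transposes of each other.

Let $z=Z\circ\xi$ and $z^\vee=Z\circ\xi^\vee$, as linear forms on $M^{\otimes r}$. By Lemma \ref{lefschetz}, their values are traces of products of $r$ operators $\alpha_m$ with Frobenius. Choose an orthonormal basis $m_i$ of $M$. Theorem \ref{spinor} gives $\End\mathbb S=\Cl(M)$, and so
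\begin{equation*}
(z,z^\vee)=q^{d_G+d_H}\tr\big(D^r\circ\Fr\mid\Cl(M)\big),\qquad D(x)=\sum_i\alpha_{m_i}x\,\alpha_{m_i}.
\end{equation*}
By \eqref{rel}, $D$ acts on $\bigwedge^jM\subset\Cl(M)$ by $\varepsilon(-1)^j(\frac12\dim M-j)$. Also
\begin{equation*}
\mathcal L(s)=\sum_jq^{(s-\frac12)(\frac12\dim M-j)}\tr\big(\Fr\mid\textstyle\bigwedge^jM\big).
\end{equation*}
Since $r$ is even, it follows that $(z,z^\vee)=q^{d_G+d_H}(\log q)^{-r}\mathcal L^{(r)}(\frac12)$.

The forms $z$ and $z^\vee$ are $S_\sigma$-invariant. By \eqref{cup}, $Z_\sigma\cdot Z_{\sigma^\vee}$ is $(z,z^\vee)$ divided by $q^{2d_G}|S_\sigma|L(1,\sigma,\Ad)$. This is the stated formula.
\end{proof}

\end{document}
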